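\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\RR}{\mathbb R}
\newcommand{\dD}{\mathcal D}\newcommand{\fF}{\mathcal F}\newcommand{\hH}{\mathcal H}
\newcommand{\kK}{\mathcal K}\newcommand{\nN}{\mathcal N}\newcommand{\oO}{\mathcal O}
\newcommand{\pP}{\mathcal P}\newcommand{\qQ}{\mathcal Q}\newcommand{\sS}{\mathcal S}
\newcommand{\tT}{\mathcal T}\newcommand{\uU}{\mathcal U}\newcommand{\xX}{\mathcal X}
\newcommand{\yY}{\mathcal Y}\newcommand{\1}{\mathbf 1}\newcommand{\eps}{\varepsilon}
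\newcommand{\dd}{\,{\rm d}}\newcommand{\sd}{\mathsf d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}\newcommand{\scal}[1]{\langle#1\rangle}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Global space-time bounds and scattering for the mass-critical stochastic nonlinear Schr\"odinger equation on $\RR$: optimal decay of the noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the defocusing quintic Schr\"odinger equation on the line, with a conservative multiplicative noise that is white and stationary in time. If the variance $F$ of the noise satisfies $\int_{|x|\ge R}F\lesssim(1+R)^{-1}$, then every $L^2$ solution obeys Strichartz bounds on $[0,\infty)$ and scatters almost surely. Neither the data nor the noise has to be small, and the noise needs no spatial regularity. No weaker condition on the size of $F$ gives these bounds, even for small data.
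\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The problem and the main statements}

This article concerns the long time behaviour of the equation
\begin{equation}\label{eq:main}
i\partial_tu+\Delta u=|u|^4u+u\circ\dot W,\qquad x\in\RR,\ t\ge0,
\end{equation}
for $L^2$ data of any size. The product is in the Stratonovich sense, and $W=\sum_k\phi_k(x)B_k(t)$. Here the $\phi_k$ are real functions and the $B_k$ are independent Brownian motions for a filtration $(\fF_t)$. We regard $\phi=(\phi_k)$ as an $\ell^2$-valued function. Our only hypothesis is on the variance $F=|\phi|^2$.

\begin{assumption}\label{as}
There is $\Lambda<\infty$ such that
\begin{equation}\label{eq:H}
\int_{|x|\ge R}F(x)\dd x\le\frac{\Lambda}{1+R}\qquad\text{for all }R\ge0.
\end{equation}
\end{assumption}

For instance, $W=V(x)B(t)$ is allowed for every measurable $V$ with $|V|\le\lambda(1+|x|)^{-1}$, however large $\lambda$ is.

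Write $\sS(t)=e^{it\Delta}$, $\nN(u)=|u|^4u$, $\xX_1=L^\infty_tL^2_x$, $\xX_2=L^5_tL^{10}_x$ and $\xX=\xX_1\cap\xX_2$. A global solution is an adapted process with continuous paths in $L^2$ such that, almost surely, $u\in\xX(0,T)$ and $\phi u\in L^2((0,T)\times\RR)$ for all $T$, and
\[
u(t)=\sS(t)u_0-\int_0^t\sS(t-s)\Big(i\nN(u)+\frac12Fu\Big)\dd s-i\int_0^t\sS(t-s)(\phi u)\cdot{\rm d}B_s
\]
in the It\^o sense.

\begin{thm}\label{th:main}
Let Assumption~\ref{as} hold, let $M<\infty$, and let $u_0$ be $\fF_0$-measurable with $\|u_0\|_{L^\infty_\omega L^2_x}\le M$. Then \eqref{eq:main} has a unique global solution. It conserves the mass pathwise, and the following hold.
\begin{enumerate}
\item On $\{u_0\ne0\}$ we have $\EE\big[\exp\big(c\|u\|^5_{\xX_2(0,\infty)}/\|u_0\|_{L^2_x}^5\big)\,\big|\,\fF_0\big]\le2$. In particular,
\begin{equation}\label{eq:bound}
\|u\|_{L^\rho_\omega\xX(0,\infty)}\le C\|u_0\|_{L^\rho_\omega L^2_x},\qquad1\le\rho<\infty.
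\end{equation}
\item There is a random $u_+\in L^2$ such that $\|u(t)-\sS(t)u_+\|_{L^2_x}\to0$ almost surely as $t\to\infty$.
\item Any two such solutions satisfy $\|u-v\|_{L^\rho_\omega\xX(0,\infty)}\le C\|u_0-v_0\|_{L^\rho_\omega L^2_x}^{\theta}$.
\end{enumerate}
Here $c>0$ depends only on $\phi$ and $M$, while $C$ and $\theta>0$ depend also on $\rho$.
\end{thm}

The assumption cannot be relaxed.

\begin{thm}\label{th:sharp}
Let $F\ge0$ be locally integrable, and suppose that \eqref{eq:H} fails for every $\Lambda$. Then there are a real $V\in L^2$ with $V^2\le F$ and non-zero data $f_n\to0$ in $L^2$ with the following property. For $W=V(x)B(t)$, any global mass-conserving solutions with $u_n(0)=f_n$ satisfy $\|u_n\|_{\xX_2(0,\infty)}/\|f_n\|_{L^2}\to\infty$ in probability.
\end{thm}

\begin{cor}
Let $F\ge0$ be locally integrable. The conclusion of Theorem~\ref{th:main} holds for all noises with variance at most $F$ if and only if \eqref{eq:H} holds for some $\Lambda$.
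\end{cor}

\begin{rmk}
The optimality concerns the bound \eqref{eq:bound} and conditions on the size of the noise. We do not know whether scattering alone persists for all $F\in L^1$.
\end{rmk}

\subsection{Background}

For $W=0$, Theorem~\ref{th:main} is due to Dodson \cite{Dod}. The stochastic $L^2$ theory began with de Bouard and Debussche \cite{BD} in the subcritical range, and Hornung \cite{Hor} obtained local solutions at the critical power.

Our starting point is the main theorem of Fan and Xu \cite{FX}. It gives \eqref{eq:bound} on a short interval $(0,T_0)$, for small data and a smooth, well localised noise, which in particular satisfies \eqref{eq:H}. The smallness of the data was removed by the same authors \cite{FX2} and, in all dimensions, by Zhang \cite{Zha}. For a stationary noise, their bounds depend on the length of the time interval.

Scattering is known when the noise fades in time. Herr, R\"ockner and Zhang \cite{HRZ} and Zhang \cite{Zha} assume finite total quadratic variation, and Fan and Zhao \cite{FZ} allow any power decay in dimension three. The result closest to ours is that of Fan, Xu and Zhao \cite{FXZ}. They treat the stationary noise $\eps V(x)\dot B$ in dimension three, with $V$ a Schwartz function and $\eps$ small in terms of $V$ and the mass. On the line, Fukuizumi, Killip and Vi\c san \cite{FKV} recently proved small data scattering for a different model, in which the noise multiplies a cubic nonlinearity. We know of no earlier bound on $(0,\infty)$ for \eqref{eq:main} with a non-zero localised noise, even a small one.

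\subsection{Difficulties in passing to infinite time}

There are three obstacles. First, since zero energy is resonant on the line, $\iint F|\sS(t)f|^2$ is infinite for most $f$. Hence even a small noise is not a perturbation of the free flow. Second, a large noise confines waves for a long time, and its linear flow cannot be controlled by a contraction argument. Third, \eqref{eq:H} is scale invariant at infinity. The noise may therefore be as strong as the Laplacian and the nonlinearity at every large scale, and its scaling limits are singular at the origin.

\subsection{Overview of the proof}

We assume $\phi\ne0$ from now on. Let $\uU(t)f$ solve \eqref{eq:main} without the nonlinearity.

\begin{prop}\label{pr:linear}
We have $\EE\big(\|\uU f\|_{\xX(0,\infty)}^2+\int_0^\infty\!\int F|\uU f|^2\big)\le C\|f\|_{L^2}^2$.
\end{prop}

As in \cite{FZ,FXZ}, we treat the It\^o correction as a damping. In place of smallness, we use that the time-integrated correlation of the solution satisfies a wave equation. This makes its diagonal almost log-convex.

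For the nonlinear problem we use Bourgain's induction on the conserved quantity \cite{Bou}. By the Markov property, it is enough to bound the solution with a uniformly positive probability; the same renewal principle is used in \cite{FKV}. For the maximal solution $u$ with datum $f$, set
\[
\pi(f)=\EE\exp\big(-\|u\|_{L^6_{t,x}}^6\big),\qquad M_c=\sup\Big\{M:\inf_{\|f\|_{L^2}\le M}\pi(f)>0\Big\}.
\]
Suppose that $M_c<\infty$. Call a sequence $(f_n)$ \emph{bad} if $\limsup\|f_n\|_{L^2}\le M_c$ and $\pi(f_n)\to0$. We measure concentration around the origin, at scales larger than one, by
\[
\nu(f)=\sup_{x\in\RR}(1+|x|)^{-1/2}\Big|\int_0^xf\Big|.
\]

\begin{prop}\label{pr:conc}
If $M_c<\infty$, then some bad sequence satisfies $\inf_n\nu(f_n)>0$.
\end{prop}

\begin{prop}\label{pr:rigid}
If $M_c<\infty$, then every bad sequence satisfies $\nu(f_n)\to0$.
\end{prop}

Hence $M_c=\infty$. The first proposition holds because, without concentration, the noise only turns mass into harmless radiation. For the second, we show that the weak limits of bad sequences form a set which is invariant under the \emph{deterministic} flow, and this contradicts Dodson's theorem. Such an invariance is a support theorem in the sense of Stroock and Varadhan \cite{SV}; see \cite{Zha} for smooth noise. Because our coefficients are large and singular, we remove the noise by a fixed small fraction at a time.

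\subsection*{Structure of the article}

Section~\ref{sec:pre} collects preliminary estimates. Section~\ref{sec:lin} treats the linear equation, and Section~\ref{sec:loc} the local theory. Propositions~\ref{pr:conc} and~\ref{pr:rigid} are proved in Sections~\ref{sec:conc} and~\ref{sec:rigid}, and the two theorems in Section~\ref{sec:end}.

\subsection*{Notations}

We write $\scal{f,g}=\int f\bar g$, and $\|f\|$ for the norm of $L^2(\RR)$ or $L^2(\RR;\ell^2)$. For a time interval $I$, $L^p(I)$ means $L^p(I\times\RR)$. The operators $P_{\le N}$ and $P_{>N}$ are sharp Fourier cut-offs, $\1_\pm$ is the indicator of $\{\pm x>0\}$, and $O_\pm f$ is the odd function equal to $f$ on $\{\pm x>0\}$. Brackets of martingales are written $[\cdot,\cdot]$. Constants may depend on $\phi$ unless we say otherwise.

\section{Preliminaries}\label{sec:pre}

\subsection{Burkholder inequality and other known results}

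Let $E=L^q_tL^r_x$ with $2\le q,r<\infty$. For predictable $E$-valued processes $G_k$, we have \cite{NVW}
\begin{equation}\label{eq:BDG}
\EE\Big\|\sum_k\int G_k\dd B_k\Big\|_E^2\lesssim\EE\Big\|\Big(\sum_k\int|G_k|^2\dd s\Big)^{1/2}\Big\|_E^2\le\EE\sum_k\int\|G_k\|_E^2\dd s.
\end{equation}
Likewise $\EE\|\sum d_j\|_E^2\lesssim\sum\EE\|d_j\|_E^2$ for martingale differences.

We also use a theorem of Kurtz and Protter \cite{KP}. If continuous adapted pairs $(H^n,B^n)$ converge in law, and the $B^n$ are martingales bounded in $L^2$, then $\int H^n{\rm d}B^n$ converges jointly with them to the integral of the limits.

\begin{thm}[Dodson \cite{Dod}]\label{th:dodson}
If $\|f\|\le M$, the solution of $i\partial_tv+\Delta v=\nN(v)$, $v(0)=f$, is global and satisfies $\|v\|_{L^6(\RR)}\le C_0(M)$. Moreover, $\sS(-t)v(t)$ converges in $L^2$ as $t\to\infty$.
\end{thm}

Identify a Hilbert--Schmidt operator $Z$ from a Hilbert space $\hH$ to $L^2$ with its kernel in $L^2(\RR;\hH)$. The Strichartz inequality of Frank, Lewin, Lieb and Seiringer \cite[Theorem~1, $d=1$, $p=q=3$]{FLLS} gives
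\begin{equation}\label{eq:FLLS}
\|\sS(t)Z\|_{L^6_{t,x}(\hH)}\lesssim({\rm tr}\,|Z|^3)^{1/3}\le\|Z\|_{\rm HS}^{2/3}\|Z\|_{\rm op}^{1/3}.
\end{equation}

Finally, we need the following classical facts; see for example \cite{Tao}.
\begin{itemize}
\item The Strichartz estimates in $\xX_1\cap L^4_tL^\infty_x\subset\xX\subset L^6$, and the smoothing estimate $\sup_x\|\sS(t)f(x)\|_{L^2_t}\lesssim\|f\|_{\dot H^{-1/2}}$.
\item The bilinear estimate $\|(\sS P_{\le N}f)(\sS P_{>N'}g)\|_{L^2_{t,x}}\lesssim N'^{-1/2}\|f\|\|g\|$ for $N'\ge2N$.
\item Multiplication by the indicator of a half-line is bounded on $\dot H^{\pm1/4}$.
\item The Christ--Kiselev lemma: an integral operator bounded from $L^p_t$ to $L^q_t$ with $p<q$, on Banach-valued functions, stays bounded when restricted to $s<t$.
\end{itemize}

\subsection{Strichartz and smoothing estimates}

Rescaling will lead to a Dirichlet problem, so we work in two settings at once.
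\begin{itemize}
\item[(L)] $\oO=\RR$, $\sd(x)=1+|x|$, $H=-\Delta+2\delta_0$ and $\Gamma=(F+\sd^{-2}){\rm d}x+\delta_0$.
\item[(D)] $\oO=\RR\setminus\{0\}$, $\sd(x)=|x|$, $H=-\Delta$ with the Dirichlet condition at $0$, and $\Gamma=(F+\sd^{-2}){\rm d}x$. In this setting all equations carry the Dirichlet condition.
\end{itemize}
A coefficient $\phi$ is \emph{admissible} if $\int_{\sd\ge R}|\phi|^2\le\Lambda/R$ for all $R>0$. In (L) this is \eqref{eq:H}. It implies $\Gamma\{\sd\ge R\}\lesssim1/R$, so by Hardy's inequality the form domain of $H$ embeds in $L^2(\Gamma)$.

Put $\tT(t)=e^{-itH}$ and $\yY=L^2({\rm d}t\otimes\Gamma)$. For a process $v$ on a possibly random time interval $I$, let
\begin{gather*}
\|v(\cdot,x)\|_*^2=\EE\int_I|v(t,x)|^2\dd t,\qquad\osc_v(l)=\sup_{|x-y|\le l}\|v(\cdot,x)-v(\cdot,y)\|_*,\\
\tn v^2=\EE\|v\|_{\xX(I)}^2+\|v(\cdot,0)\|_*^2+\int_0^\infty\osc_v(l)^2\frac{{\rm d}l}{l^2}.
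\end{gather*}
Since $v(\cdot,0)=0$ in (D), in both settings we have
\begin{equation}\label{eq:Y}
\EE\|v\|_\yY^2\lesssim\sum_j2^{-j}\sup_{\sd(x)\le2^j}\|v(\cdot,x)\|_*^2\lesssim\tn v^2,\qquad\sum_j2^{-j}\osc_v(\eps2^j)^2\lesssim\eps\tn v^2.
\end{equation}
We measure adapted data $(v_0,f_1,f_2,g)$, with $g$ taking values in $\ell^2$, by
\[
\dD^2=\EE\big(\|v_0\|^2+\|f_1\|^2_{L^1_tL^2_x+L^{6/5}}+\|f_2\|_\yY^2+\|g\|^2_{L^2_{t,x}}\big).
\]
The estimates below are stated on $[0,\infty)$. By cutting off the forcing, they also hold between any two stopping times.

\begin{lem}\label{le:T}
The process $v=\tT(t)v_0+\int_0^t\tT(t-s)\big((f_1+f_2\Gamma)\dd s+g\cdot{\rm d}B\big)$ satisfies $\tn v\le C(\Lambda)\dD$. For deterministic data with $g=0$, also $\|v\|_{L^4_tL^\infty_x}\lesssim\dD$. Moreover,
\begin{equation}\label{eq:mass}
{\rm d}\|v\|^2=\Big(2\re\scal{f_1,v}+2\re\int f_2\bar v\dd\Gamma+\|g\|^2\Big){\rm d}t+2\re\scal{g,v}\cdot{\rm d}B.
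\end{equation}
\end{lem}

\begin{proof}
There are bounded operators $E_\pm$ on $L^2$ such that
\begin{equation}\label{eq:E}
\1_\pm\tT(t)=\1_\pm\sS(t)E_\pm.
\end{equation}
In (D), take $E_\pm=O_\pm$. In (L), let $E_+f-O_+f$ be the Fourier multiplier $\xi/(\xi+i)$ applied to $\1_-(f+f(-\cdot))$. This function is supported in $x\le0$ and vanishes for odd $f$. For even $f$ it makes $(\partial_x-1)E_+f$ odd, which encodes the boundary condition. The operator $E_-$ is defined by reflection.

The Strichartz estimates for $\tT v_0$ follow from \eqref{eq:E}. The smoothing estimate bounds the trace at $0$, because the multiplier vanishes at $\xi=0$. It also gives
\[
\osc_{\tT v_0}(l)^2\lesssim\sum_\pm\EE\int\min(1,l^2\xi^2)|\xi|^{-1}|\widehat{E_\pm v_0}|^2\dd\xi.
\]
Integrating against $l^{-2}{\rm d}l$ settles the homogeneous term.

For $f_2$ we follow Kato \cite{Kat}. For $\im k>0$, the kernel of $(H-k^2)^{-1}$ is
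\[
G(x,y)=\frac i{2k}\big(e^{ik|x-y|}+re^{ik(|x|+|y|)}\big),
\]
with $r=(ik-1)^{-1}$ in (L) and $r=-1$ in (D). Hence $|G(x,y)-G(x',y)|\lesssim\min(|x-x'|,\sd(y))$. Also $|G(0,y)|\le\frac12$ in (L), where $\Gamma$ is finite, and $G(0,y)=0$ in (D). Plancherel's theorem in $t$ then bounds the trace, and gives
\[
2^{-j/2}\osc(2^j)\lesssim\sum_m2^{-|m-j|/2}\|\1_{2^m\le\sd<2^{m+1}}f_2\|_{L^2_\omega\yY}
\]
for this term. The right hand side is square summable in $j$.

The remaining bounds for $f_1$ and $f_2$ follow from the homogeneous ones by duality and the Christ--Kiselev lemma, as in \cite{RS}. For the oscillation, apply that lemma to $(2^{-j/2}(v(t,x_j)-v(t,y_j)))_j\in L^2_t\ell^2$, with arbitrary points satisfying $|x_j-y_j|\le2^j$. The bounds for $g$ follow from Doob's inequality, \eqref{eq:BDG} and It\^o's isometry.

For a dense set of data, $v$ takes values in the form domain of $H$, and \eqref{eq:mass} is the usual It\^o formula. It extends to all data by continuity.
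\end{proof}

\subsection{The damped equation}

We have $i\Delta-\frac12F=-iH+b\Gamma$ for a function $b$ with $|b|\le2$. This operator, defined through its form, generates a contraction semigroup $\pP(t)$.

\begin{lem}\label{le:P}
The equation ${\rm d}v=(i\Delta v-\frac12Fv+f_1+f_2\Gamma){\rm d}t+g\cdot{\rm d}B$, $v(0)=v_0$, has a unique solution with $\tn v<\infty$, and $\tn v\le C\dD$. In (D), $C$ depends only on $\Lambda$.
\end{lem}

\begin{proof}
Uniqueness follows from \eqref{eq:mass}. For a dense set of data, the semigroup gives a solution in the form domain. It suffices to estimate this solution on $[0,T]$, uniformly in $T$. With $a^2=\EE\|\phi v\|_{L^2(0,T)}^2$, Lemma~\ref{le:T} gives
\[
a^2\lesssim\dD^2+\dD\tn v,\qquad\tn v\lesssim\dD+a+\|v(\cdot,0)\|_*.
\]
This is enough in (D).

In (L), write Duhamel's formula with $\sS$ instead of $\tT$. The free resolvent kernel is $\frac12$-Lipschitz and $\Gamma$ is finite, so the proof of Lemma~\ref{le:T} gives $\|v(\cdot,x)-v(\cdot,0)\|_*\lesssim(1+|x|)(\dD+a)$. Integrate the square against $F$ over a bounded set on which $F\not\equiv0$. We get $\|v(\cdot,0)\|_*\lesssim\dD+a$, and the claim follows.
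\end{proof}

\section{The linear equation -- proof of Proposition~\ref{pr:linear}}\label{sec:lin}

We prove a more complete statement, in both settings. Let
\[
\qQ z(t)=-i\int_0^t\pP(t-s)(\phi z)\cdot{\rm d}B_s,\qquad\|z\|_F^2=\EE\|\phi z\|^2_{L^2(0,\infty)}.
\]
By \eqref{eq:mass} and Lemma~\ref{le:P}, we have $\|\qQ z\|_F\le\|z\|_F$ and $\tn{\qQ z}\lesssim\|z\|_F$.

\begin{prop}\label{pr:full}
The norm of $\qQ^m$ with respect to $\|\cdot\|_F$ decays geometrically in $m$. The equation
\begin{equation}\label{eq:lin}
{\rm d}v=\Big(i\Delta v-\frac12Fv+f_1+f_2\Gamma\Big){\rm d}t+(g-i\phi v)\cdot{\rm d}B,\qquad v(0)=v_0,
\end{equation}
has a unique solution with $\tn v<\infty$, and $\tn v\le C\dD$. In (D), $C$ depends only on $\Lambda$. In (L), this is so on the time interval $[0,1]$, where $\phi=0$ is also allowed.
\end{prop}

Fix $\|f\|=1$, $\sigma\in[\frac12,1)$ and $T<\infty$. The process $u=\sum_m\sigma^m\qQ^m\pP f$ solves ${\rm d}u=(i\Delta u-\frac12Fu){\rm d}t-i\sigma\phi u\cdot{\rm d}B$, and $\EE\|u(t)\|^2\le1$. We work on $[0,T]$ and put
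\[
w(x)=\|u(\cdot,x)\|_*,\qquad A=1+\int Fw^2<\infty.
\]
Lemma~\ref{le:P} gives $\tn u^2\lesssim A$. Our task is to bound $A$. No constant below depends on $f$, $\sigma$ or $T$.

\subsection{A wave equation for the correlation}

Define
\begin{gather*}
\varrho_t(x,h)=\EE\big[u(t,x+h)\overline{u(t,x-h)}\big],\qquad\gamma=\int_0^T\varrho_t\dd t,\\
D(x,h)=F(x+h)+F(x-h)-2\sigma^2\phi(x+h)\cdot\phi(x-h).
\end{gather*}
Then $\frac14|\phi(x+h)-\phi(x-h)|^2\le D\le2F(x+h)+2F(x-h)$. It\^o's product rule gives, in distributions,
\[
i\partial_x\partial_h\gamma=q:=\tfrac12D\gamma+\varrho_T-\varrho_0.
\]
The function $\gamma$ is continuous. It tends to $0$ as $|x|\to\infty$, because $w$ is uniformly continuous and square integrable. Integrating over a half-strip gives
\begin{equation}\label{eq:pm}
\begin{split}
p(x,h)&:=w(x)^2-\re\gamma(x,h)=\int_x^\infty\!\!\int_0^h\im q,\\
m(x,h)&:=\im\gamma(x,h)=\int_x^\infty\!\!\int_0^h\re q.
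\end{split}
\end{equation}
This holds for all $h\ge0$, provided $x>h$ in (D). By Cauchy--Schwarz,
\begin{equation}\label{eq:convex}
w(x)^2\le w(x+h)w(x-h)+p(x,h).
\end{equation}
If $w(x\mp h)=w(x)-d$ with $d>\sqrt{|p(x,h)|}$, then \eqref{eq:convex} gives $w(x\pm h)(w(x)-d)>w(x)^2-d^2$. Thus large increments persist:
\begin{equation}\label{eq:persist}
w(x)-w(x\mp h)=d>\sqrt{|p(x,h)|}\quad\Longrightarrow\quad w(x\pm h)-w(x)>d.
\end{equation}

\begin{lem}\label{le:unit}
In (L), we have $w(x)\lesssim1+|x|$, and $|m(x,h)|\lesssim h$ for $|x|\le2$ and $h\le1$.
\end{lem}

\begin{proof}
Let $h\le h_0=(16\|F\|_{L^1})^{-1}$, and let $P$ be the supremum of $|p|$ over the strip $\RR\times[0,h]$. Double integrals in this proof are over that strip, so $\iint D\le\frac14$.

As $w$ is bounded, \eqref{eq:persist} shows that its increments over distances at most $h$ do not exceed $\sqrt P$. Hence on the strip
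\[
|\gamma|\le(w+\sqrt P)^2\le2\re\gamma+4P.
\]
Letting $x\to-\infty$ in \eqref{eq:pm} gives $\iint D\re\gamma\le4h$. Therefore $\iint D|\gamma|\le8h+P$, and $P\le\iint|q|\le6h+P/2$. It follows that $P\le12h$, $|m|\le12h$ and $\iint Dw^2\le7h$.

Take $h=h_0$. Since $\phi$ is not constant, the lower bound on $D$ shows that $w\lesssim1$ at some point of a fixed bounded interval. The bound on the increments then gives $w\lesssim1+|x|$. This also bounds $m$ for $h_0\le h\le1$.
\end{proof}

\subsection{Summation over the scales}

We work on $x>0$; the other half-line is symmetric. The index $j$ runs over the integers $j\ge0$ in (L), and over all integers in (D). For dyadic $\kappa\le2^{-4}$, put
\begin{gather*}
h_j=\kappa2^j,\qquad J_j=[2^{j-1},2^{j+2}],\qquad w_j=\sup_{[0,2^{j+3}]}w,\\
P_j=\sup_{J_j\times[0,h_j]}|p|,\qquad\Theta_j=P_j+\kappa^2w_j^2.
\end{gather*}
We have $\sum2^{-j}w_j^2\lesssim A$ by \eqref{eq:Y}, and $\int_{J_j}D\dd x\lesssim2^{-j}$ for $h\le4h_j$. Define
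\[
\mathbf p(\kappa)=\sum_j\frac{P_j}{h_j},\qquad\mathbf h(\kappa)=\sum_j\frac1{h_j}\int_{2^j}^{2^{j+1}}\!\!\!\int_0^{h_j}Dw^2,\qquad\mathbf m(\kappa)=\sum_j\frac1{h_j}\int_{2^j}^{2^{j+1}}\!\!\!\int_0^{h_j}D|m|.
\]
We use the last definition for all dyadic $\kappa\le\frac14$. Note that $\sum\Theta_j/h_j\lesssim\mathbf p(\kappa)+\kappa A$.

\begin{lem}\label{le:three}
With the sum taken over dyadic $\kappa'$, we have
\begin{align}
\mathbf p(\kappa)&\lesssim1+\textstyle\sum_{\kappa'\le4\kappa}\mathbf m(\kappa'),\label{eq:a}\\
\mathbf h(\kappa/2)&\lesssim1+\mathbf p(\kappa)+\kappa A,\label{eq:b}\\
\mathbf m(\kappa)&\lesssim\kappa^{1/4}\big(\mathbf h(\kappa)+\mathbf p(\kappa)+\kappa A\big).\label{eq:c}
\end{align}
\end{lem}

\begin{proof}
For \eqref{eq:a}, we use the first line of \eqref{eq:pm} with $x\in J_j$ and $h\le h_j$. Consider first a kernel $\psi(x+h)\overline{\psi(x-h)}$ in place of $q$, and let $\psi_x=\1_{[x,\infty)}\psi$. The integral then equals
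\[
\frac1{2\pi}\int\frac{1-\cos2h\xi}{2\xi}|\widehat{\psi_x}|^2\dd\xi+O\Big(h\int_{x-h}^{x+2h}|\psi|^2\Big).
\]
Split $\psi$ at frequency $1/h_j$, and use the boundedness of $\1_{[x,\infty)}$ on $\dot H^{\pm1/4}$. The first term is then at most $Ch_j\int\min(|h_j\xi|,|h_j\xi|^{-1})^{1/2}|\hat\psi|^2$. After division by $h_j$, both terms sum to $O(\|\psi\|^2)$. So $\varrho_0$ and $\varrho_T$ contribute $O(1)$ to $\mathbf p$.

The term $\frac12Dm$ contributes at most $\iint_{h\le2\kappa x}D|m|/h$, where the integral is over $x\ge\frac12$ in (L). In (L), the part $x\le1$ is $O(1)$ by Lemma~\ref{le:unit}. A dyadic decomposition in $x$ and $h$ now gives \eqref{eq:a}.

For \eqref{eq:b}, let
\[
e(x,h)^2=\|u(\cdot,x+h)-u(\cdot,x-h)\|_*^2=2p(x,h)+w(x+h)^2+w(x-h)^2-2w(x)^2.
\]
Integrate this against a smooth bump adapted to $J_j$, and move the second difference onto the bump. For $h\le h_j$ the result is $O(2^j\Theta_j)$. Hence there is $x_j\in[2^j,\frac322^j]$ with $e(x_j\pm h_j/2,h_j/2)^2\lesssim\Theta_j$.

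Next, $m(x,2h)-m(x+h,h)-m(x-h,h)$ is the imaginary part of the scalar product of $u(\cdot,x+2h)-u(\cdot,x)$ with $u(\cdot,x-2h)-u(\cdot,x)$. Its modulus is thus at most $e(x+h,h)e(x-h,h)$. Let $\chi_j$ be the average of the indicators of the two intervals $[x_j,x_{j+1}\pm h_j]$. By \eqref{eq:pm},
\[
\frac1{h_j}\int\!\!\int_0^{h_j}\chi_j\re q=\frac{m(x_j,h_j)}{h_j}-\frac{m(x_{j+1},h_{j+1})}{h_{j+1}}+O\Big(\frac{\Theta_{j+1}}{h_{j+1}}\Big).
\]
We sum over $j$. The end terms are at most $w_j^2/h_j$, which tends to $0$ as $|j|\to\infty$. In (L), the end term at $j=0$ is $O(1)$ by Lemma~\ref{le:unit}.

On the left, $\re q=\frac12Dw^2-\frac12Dp+\re(\varrho_T-\varrho_0)$, and the last two terms contribute $O(\mathbf p+1)$. Finally, $\chi_{j-1}+\chi_j\ge\frac12$ on $[2^j,2^{j+1}]$, and in (L) the term $j=0$ of $\mathbf h$ is $O(1)$. This proves \eqref{eq:b}.

For \eqref{eq:c}, let $x\in[2^j,2^{j+1}]$ and $h\le h_j$. By \eqref{eq:persist}, an increment $|w(x\pm h)-w(x)|$ larger than $\sqrt{P_j}$ persists for at least $c/\kappa$ steps inside $J_j$. Such an increment is therefore $O(\kappa w_j)$. So in all cases $w(x\pm h)\le w(x)+C\sqrt{\Theta_j}$. As $|w^2-\re\gamma|\le\Theta_j$, we obtain
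\[
m^2=(|\gamma|-\re\gamma)(|\gamma|+\re\gamma)\lesssim\sqrt{\Theta_j}\,\big(w+\sqrt{\Theta_j}\big)^3.
\]
Young's inequality gives $|m|\lesssim\kappa^{1/4}(w^2+\Theta_j/\kappa)$, and \eqref{eq:c} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:full}]
In the definition of $\mathbf m$ we have $|m|\le w_j\osc_u(2h_j)$. So \eqref{eq:Y} gives $\mathbf m(\kappa)\lesssim\kappa^{1/2}A$, and \eqref{eq:a} gives $\mathbf p(\kappa)\lesssim1+\kappa^{1/2}A$.

By Lemma~\ref{le:three}, a bound $\mathbf p(\kappa)\lesssim1+\kappa^aA$ for all $\kappa$, with $0<a\le1$, implies the same bound with $a+\frac14$. After three steps,
\[
\mathbf p(\kappa)\lesssim1+\kappa^{5/4}A.
\]
Let $Y=\int w^2x^{-2}{\rm d}x$, over $x>1$ in (L) and over $x>0$ in (D). Take $h=\kappa x$ in \eqref{eq:convex}, integrate against $x^{-2}$, and apply Cauchy--Schwarz. Using Lemma~\ref{le:unit} in (L), we get
\[
Y\le\sqrt{1-\kappa^2}\,(Y+C)+C\kappa\,\mathbf p(\kappa),\qquad\text{and hence}\qquad Y\lesssim\kappa^{-2}+\kappa^{1/4}A.
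\]
On $[2^j,2^{j+1}]$, compare $w$ with its averages over intervals of length $\eps2^j$. By \eqref{eq:Y}, this gives $\int_0^\infty Fw^2\lesssim1+Y/\eps+\eps A$. Adding the other half-line,
\[
A\lesssim\eps^{-1}\kappa^{-2}+(\eps^{-1}\kappa^{1/4}+\eps)A.
\]
Choosing first $\eps$ and then $\kappa$ small, we conclude that $A\lesssim1$.

Now let $T\to\infty$ and $\sigma\to1$. Distinct Wiener chaoses are orthogonal, so $\sum_m\|\qQ^m\pP f\|_F^2\lesssim\|f\|^2$. The terms are non-increasing, so the $m$-th is at most $C\|f\|^2/(m+1)$. Repeated use of It\^o's isometry gives
\[
\|\qQ^{m+1}z\|_F^2=\EE\sum_k\int_0^\infty\|\qQ^m\pP\psi\|_F^2\Big|_{\psi=\phi_kz(s)}\dd s\le\frac C{m+1}\|z\|_F^2.
\]
Thus some power of $\qQ$ is a strict contraction. Equation \eqref{eq:lin} reads $v=v^{(0)}+\qQ v$, with $v^{(0)}$ given by Lemma~\ref{le:P}. It is solved by the Neumann series.

It remains to prove the last assertion. In (L), on a time interval of length $s$, averaging in $x$ over a length $\sqrt s$ gives $\EE\|v\|_\yY^2\lesssim\sup_x\|v(\cdot,x)\|_*^2\lesssim\sqrt s\,\tn v^2$. So Lemma~\ref{le:T} solves \eqref{eq:lin} by contraction on intervals whose length depends only on $\Lambda$.
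\end{proof}

\begin{rmk}\label{rm:weak}
Suppose that an adapted, weakly continuous $v$ has paths in $\xX_1$ with $\iint(F+\sd^{-2})|v|^2<\infty$, and satisfies \eqref{eq:lin} against test functions in $C_c^\infty(\oO)$. Then $v$ is the solution above. Indeed, after localising and viewing the terms with $\phi$ as forcing, this is uniqueness for the free equation on $\oO$. In (D), a free solution $z$ with $z/x\in L^2_{t,x}$ has odd extensions which solve the free equation on $\RR$. The reason is that cutting off an odd test function at distance $l$ from the origin makes an error $O(l^{1/2})$.
\end{rmk}

\section{Local theory and stability}\label{sec:loc}

Following \cite{BD}, multiply $\nN(u(t))$ by a smooth cut-off which equals one while $\|u\|_{L^6(0,t)}\le\eta$, and vanishes once this norm exceeds $2\eta$. The resulting map is $C\eta^4$-Lipschitz from $L^6$ to $L^{6/5}$. For small $\eta$, Proposition~\ref{pr:full} and the contraction principle therefore give a unique solution until its $L^6$ norm reaches $\eta$.

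Iterating, we obtain in both settings a unique maximal solution, whose $L^6$ norm is infinite if its lifetime is finite. It is a measurable function of the datum and the noise, and it is strong Markov by uniqueness. It conserves the mass by \eqref{eq:mass}. On any stochastic interval $[0,\tau]$,
\begin{equation}\label{eq:apriori}
\tn u^2\lesssim\|u_0\|^2+\EE\|u\|_{L^6(0,\tau)}^{10}.
\end{equation}
Data are deterministic until Section~\ref{sec:end}. For $T\le\infty$, put $\ell_T(r)^2=\EE\|\uU r\|_{L^6(0,T)}^2$. This is a seminorm, and $\ell_T(r)\lesssim\|r\|$.

\begin{lem}\label{le:stab}
Let $u,v$ be solutions whose $L^6(0,\tau)$ norms are at most $K$, and let $r\in L^2$. Then $z=u-v-\uU r$ satisfies
\[
\EE\|z\|^2_{\xX(0,\tau)}\le e^{C(1+K^6)}\big(\|z(0)\|^2+\EE\|\uU r\|_{L^6(0,\tau)}^2\big).
\]
\end{lem}

\begin{proof}
Cut $[0,\tau]$ by stopping times into at most $1+2(K/\eta)^6$ intervals on which $u$ and $v$ have $L^6$ norm at most $\eta$. On each of them, $\|\nN(u)-\nN(v)\|_{L^{6/5}}\lesssim\eta^4(\|z\|_{L^6}+\|\uU r\|_{L^6})$. Apply Proposition~\ref{pr:full}, absorb the term with $z$, and iterate.
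\end{proof}

Taking $v=0$ and $r=0$ shows that $M_c>0$. If $M<M_c$, there are $K,c>0$ such that $\PP(\|u\|_{L^6(0,\infty)}<K)\ge c$ whenever $\|u_0\|\le M$. Restart the solution each time $\|u\|^6_{L^6(0,t)}$ has grown by $K^6$. Since the mass is conserved, we find
\begin{equation}\label{eq:renewal}
\PP\big(\|u\|_{L^6(0,\infty)}^6\ge nK^6\big)\le(1-c)^n\qquad\text{for }\|u_0\|\le M.
\end{equation}

\begin{cor}\label{co:remove}
For $M<M_c$ and $\eps>0$, there are $K,\eps'>0$ with the following property. If $\|u_0-r\|\le M$ and $\ell_T(r)\le\eps'$ for some $T\le\infty$, then $\PP(\|u\|_{L^6(0,T)}\le K)\ge1-\eps$.
\end{cor}

\begin{proof}
Let $v$ start from $u_0-r$. By \eqref{eq:renewal}, choose $K$ with $\PP(\|v\|_{L^6(0,\infty)}\ge K-1)\le\eps/2$. Stop at $T$, or earlier if the $L^6$ norm of $u$ or $v$ reaches $K$. By Lemma~\ref{le:stab}, the probability that $\|u-v\|_{L^6}\ge1$ by then is at most $C_K\eps'^2$.
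\end{proof}

\section{Concentration -- proof of Proposition~\ref{pr:conc}}\label{sec:conc}

We work in (L) and suppose that $M_c<\infty$, so that bad sequences exist. Throughout, $u_n$ are solutions whose data $f_n$ form a bad sequence. Each $\tau_n$ is a bounded stopping time with $\|u_n\|_{L^6(0,\tau_n)}\le K$, where $K$ does not depend on $n$. Norms of $u_n$ are taken on $[0,\tau_n]$, and $w_n(x)=\|u_n(\cdot,x)\|_*$. By \eqref{eq:apriori}, $\tn{u_n}$ is bounded. By the Markov property,
\begin{equation}\label{eq:stillbad}
\EE\,\pi(u_n(\tau_n))\le e^{K^6}\pi(f_n)\to0.
\end{equation}

\subsection{A large norm requires the noise}

The next lemma uses a separation of frequencies, as in \cite{CKSTT}. High frequencies see the whole line, while low frequencies see two half-lines.

\begin{lem}\label{le:active}
Let $K>3C_0(2M_c)$, and suppose that $\PP(\|u_n\|_{L^6}=K)\to1$. Then $\liminf\int Fw_n^2>0$.
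\end{lem}

\begin{proof}
Suppose that $\alpha_n^2=\int Fw_n^2\to0$ along a subsequence. Then $w_n(x_n)\to0$ for some bounded sequence $x_n$. We translate $x_n$ to the origin; the translates of $F$ satisfy \eqref{eq:H} uniformly. Dropping the index $n$, set
\[
v=\sS f-i\int_0^t\sS(t-s)\nN(u)\dd s,\qquad v^\pm=\sS O_\pm f-i\int_0^t\sS(t-s)O_\pm\nN(u)\dd s.
\]
By Doob's inequality and the dual smoothing estimate, $P_{>N}(u-v)$ is $O((1+N^{-1/2})\alpha_n)$ in $L^2_\omega\xX_1$.

The process $O_\pm u$ solves the odd extension of the equation for $u$, with the extra source $\mp2iu(t,0)\delta_0'$. For odd $\psi=P_{\le1}\psi$, we have $\|\partial_x\sS\psi(\cdot,0)\|_{L^2_t}+\|\phi\sS\psi\|_{L^2_{t,x}}\lesssim\|\psi\|$, by the smoothing estimate and Lemma~\ref{le:T} in (D). By duality, $P_{\le1}(O_\pm u-v^\pm)\to0$ in $L^2_\omega\xX_1$.

We may therefore fix one sample for each $n$, and numbers $N_n'\to0$, such that $\|u\|_{L^6}=K$, $\|u\|_{\xX_2}$ is bounded, and
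\[
P_{>N'}(u-v)\to0,\qquad P_{\le1}(O_\pm u-v^\pm)\to0\qquad\text{in }\xX_1.
\]
Now $\nN(u)$ is bounded in $L^1_tL^2_x$. By Minkowski's inequality, the $\xX_1$ norms of the pieces of $v$ and $v^\pm$ in disjoint frequency bands are square summable, uniformly in $n$. So there are $N=N_n$ and $L=L_n\to\infty$, with $N'\le N/L$ and $LN\le1$, such that the pieces in the band $[N/L,LN]$ tend to $0$. Put
\[
y=P_{>LN}v,\qquad z^\pm=P_{\le N/L}v^\pm,\qquad z=\1_+z^++\1_-z^-.
\]
The boundedness of $\1_\pm$ on $\dot H^{1/4}$ gives $\|P_{>LR}\1_\pm P_{\le R}\|_{\rm op}\lesssim L^{-1/4}$ for all $R$. Hence, in $\xX_1$,
\[
P_{>N}u=y+o(1),\qquad P_{\le N}u=\sum_\pm P_{\le N}\1_\pm P_{\le LN}O_\pm u+o(1)=z+o(1).
\]
Interpolation with $\xX_2$ gives $u=y+z+o(1)$ in $L^6$.

Consider two solutions $a,a'$ of the free equation with data bounded in $L^2$ and forcing bounded in $L^1_tL^2_x$. Suppose that their frequencies lie below $R$ and above $LR$ respectively. The bilinear estimate and Bernstein's inequality give $\iint|a|^4|a'|^2\lesssim1/L$, so $\|aa'\|_{L^3}\lesssim L^{-1/4}$ by H\"older. It follows that $\nN(u)=\nN(y)+\nN(z)+o(1)$ in $L^{6/5}$. Taking one factor to be a free test solution, it also follows that the Duhamel integrals of
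\[
P_{\le N}\nN(y),\qquad P_{\le N}O_\pm\nN(y),\qquad P_{>N}\nN(z),\qquad P_{>N}\nN(z^\pm)
\]
tend to $0$ in $\xX_1$. Since $O_\pm\nN(z)=\nN(z^\pm)$, we conclude that
\begin{align*}
y&=\sS P_{>N}f-i\int_0^t\sS(t-s)\nN(y)\dd s+o(1),\\
z^\pm&=\sS P_{\le N}O_\pm f-i\int_0^t\sS(t-s)\nN(z^\pm)\dd s+o(1).
\end{align*}
The errors vanish in $\xX_1$ and are bounded in $\xX_2$, so they vanish in $L^6$. Compare $y$ and $z^\pm$ with the exact deterministic solutions, by the argument of Lemma~\ref{le:stab} with the free Strichartz estimates. Theorem~\ref{th:dodson} then gives $K\le3C_0(2M_c)+o(1)$, a contradiction.
\end{proof}

\subsection{Incoherent forcing}

For $g\in L^2_{t,x}$ with values in $\ell^2$, define its \emph{coherence} by
\[
\coh(g)^2=\sup_{t\ge0,\ \|\psi\|=1}\ \int_0^t\big|\scal{g(s),\pP(t-s)^*\psi}\big|^2\dd s.
\]
This is a seminorm, and $\coh(g)\le\|g\|_{L^2_{t,x}}$. The adjoint $\pP^*$ is the complex conjugate of $\pP$, so it obeys the same estimates. Decomposing dyadically in $\sd$, we find
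\[
\int|\phi||z||\psi|\lesssim\|z\|_{L^6_x}\|\psi\|_{L^\infty_x}^{1/3}\sum_j2^{-j/2}\min\big(\|\psi\|,2^j\|\psi/\sd\|\big)^{2/3}.
\]
The sum is at most $C\|\psi\|^{1/6}\|\psi/\sd\|^{1/2}$. H\"older's inequality in time, with the bounds in $L^4_tL^\infty_x$ and $\yY$, then gives
\begin{equation}\label{eq:coh}
\coh(\phi z)\lesssim\|z\|_{L^6}.
\end{equation}
We call a sequence of adapted processes $g_n$ \emph{incoherent} if $\EE\|g_n\|_{L^2_{t,x}}^2$ is bounded and $\EE\coh(g_n)^2\to0$.

\begin{lem}\label{le:incoh}
Let $r_n$ solve \eqref{eq:lin} with data $(0,0,0,-ig_n)$, where $(g_n)$ is incoherent. Then $\EE\|r_n\|_{L^6(0,\infty)}^2\to0$.
\end{lem}

\begin{proof}
First let $g$ be deterministic. Let $\hH=L^2(\RR_+;\ell^2)$, and consider $Z(t)=(\1_{s<t}\pP(t-s)g(s))_s\in L^2(\RR;\hH)$. Then $\|Z(t)\|_{\rm op}\le\coh(g)$. We claim that
\begin{equation}\label{eq:square}
\|Z\|_{L^6_{t,x}(\hH)}\lesssim\|g\|_{L^2_{t,x}}^{2/3}\coh(g)^{1/3}.
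\end{equation}
By Lemma~\ref{le:T}, the function $Y(t)=\tT(-t)Z(t)$ satisfies
\[
\|Y(t_2)-Y(t_1)\|_{\rm HS}^2\lesssim\int_{t_1}^{t_2}\big(\|g(t)\|^2+\|Z(t)\|^2_{L^2(\Gamma;\hH)}\big)\dd t.
\]
By Lemma~\ref{le:P}, the measure on the right has total mass $O(\|g\|_{L^2_{t,x}}^2)$.

We use the step function decomposition of \cite{HHK}. Bisect $\RR_+$ repeatedly into $2^l$ intervals of equal measure. On each of them, let $Y_l$ be the value of $Y$ at the left endpoint. Then $Y_0=0$ and $Y_l\to Y$ uniformly. The difference $Y_{l+1}-Y_l$ has at most $2^l$ non-zero steps. Each has Hilbert--Schmidt norm $O(2^{-l/2}\|g\|_{L^2_{t,x}})$ and operator norm at most $2\coh(g)$. By \eqref{eq:FLLS} and \eqref{eq:E},
\[
\|\tT(Y_{l+1}-Y_l)\|_{L^6_{t,x}(\hH)}\lesssim2^{l/6}2^{-l/3}\|g\|_{L^2_{t,x}}^{2/3}\coh(g)^{1/3}.
\]
Summing over $l$ proves \eqref{eq:square}.

By \eqref{eq:BDG}, \eqref{eq:square} and H\"older, the process $r_n^{(0)}=-i\int_0^t\pP(t-s)g_n\cdot{\rm d}B$ tends to $0$ in $L^2_\omega L^6$. By \eqref{eq:coh}, the sequence $\phi r_n^{(0)}$ is again incoherent. By induction, $\qQ^mr_n^{(0)}\to0$ in $L^2_\omega L^6$ for every $m$. Finally, the series $r_n=\sum_m\qQ^mr_n^{(0)}$ converges uniformly in $n$, by Proposition~\ref{pr:full}.
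\end{proof}

A bad sequence has no mass to spare for radiation of this kind.

\begin{lem}\label{le:orth}
If $(g_n)$ is incoherent and $g_n$ vanishes after $\tau_n$, then $\EE\int_0^{\tau_n}\scal{\phi u_n,g_n}\dd t\to0$.
\end{lem}

\begin{proof}
Let $(f_n')$ be any bad sequence, and let $\psi_n$ be bounded in $L^2$ with $\ell_\infty(\psi_n)\to0$. Then $\scal{f_n',\psi_n}\to0$. Otherwise, along a subsequence, subtracting from $f_n'$ its projection onto $\psi_n$ would bring its norm below some $M<M_c$. This would contradict Corollary~\ref{co:remove}.

Take $r_n$ as in Lemma~\ref{le:incoh}. Then $r_n(\tau_n)$ is bounded in $L^2_\omega L^2_x$, and $\EE\,\ell_\infty(r_n(\tau_n))^2=\EE\|r_n\|^2_{L^6(\tau_n,\infty)}\to0$. By \eqref{eq:stillbad} and the first paragraph, $\scal{u_n(\tau_n),r_n(\tau_n)}\to0$ in probability, and hence in $L^1_\omega$. Polarising \eqref{eq:mass} gives
\[
\EE\scal{u_n(\tau_n),r_n(\tau_n)}=\EE\int_0^{\tau_n}\big(\scal{\phi u_n,g_n}-i\scal{\nN(u_n),r_n}\big)\dd t.
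\]
The last term is at most $K^5\,\EE\|r_n\|_{L^6}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:conc}]
Fix $K$ as in Lemma~\ref{le:active}. Since $\pi(f_n)\to0$, we can choose $\tau_n$ with $\PP(\|u_n\|_{L^6}=K)\to1$. Let $\nu_n=\sup_{t\le\tau_n}\nu(u_n(t))$.

For small $\eps$, let $u_n^\eps(t,x)$ be the average of $u_n(t)$ over $[x,x+\eps\sd(x)]$. Then $|u_n^\eps|\lesssim\eps^{-1}\sd^{-1/2}\nu_n$, so $\|u_n^\eps\|_{L^6}^6\lesssim(\nu_n/\eps)^4\|u_n\|_\yY^2$. Also $\EE\|\phi(u_n-u_n^\eps)\|_{L^2_{t,x}}^2\lesssim\eps$ by \eqref{eq:Y}. With \eqref{eq:coh}, this gives
\[
\EE\coh(\1_{[0,\tau_n]}\phi u_n)^2\lesssim\eps+\eps^{-4/3}(\EE\nu_n^2)^{2/3}.
\]
If $\EE\nu_n^2\to0$, then Lemma~\ref{le:orth} applies to $g_n=\1_{[0,\tau_n]}\phi u_n$, and this contradicts Lemma~\ref{le:active}.

So $\PP(\nu_n\ge c)\ge c$ along a subsequence, for some $c>0$. Stop $u_n$ when $\nu$ first reaches $c$, or at $\tau_n$ if that comes earlier. By \eqref{eq:stillbad}, suitable samples of the stopped solutions form a bad sequence with $\nu\ge c$.
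\end{proof}

\section{Removing the noise -- proof of Proposition~\ref{pr:rigid}}\label{sec:rigid}

\subsection{The set of weak limits}

Suppose that a bad sequence satisfies $|\int_0^{x_n}f_n|\ge c\sqrt{\lambda_n}$, where $\lambda_n=1+|x_n|$. Passing to a subsequence, we have two cases. If $\lambda_n$ is bounded, we reset $\lambda_n=1$ and take (L) as the limiting setting. If $\lambda_n\to\infty$, we take (D).

Rescale by $u\mapsto\lambda_n^{1/2}u(\lambda_n^2t,\lambda_nx)$. The $n$-th equation then has coefficient $\phi^n=\lambda_n\phi(\lambda_n\cdot)$, with $\int_{|x|\ge R}|\phi^n|^2\le\Lambda/R$. All the norms used so far are invariant when $\Gamma$ is rescaled accordingly. So the previous results hold for the $n$-th equation, with constants independent of $n$. From now on, a bad sequence is one whose $n$-th term is a datum for the $n$-th equation, and $\ell^n_T$ refers to that equation.

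Let $\kK$ be the set of weak limits of bad sequences, along subsequences of $n$. It contains a non-zero function, by the choice of $\lambda_n$. We equip the ball of radius $M_c+1$ with a metric for the weak topology. A diagonal argument shows that $\kK$ is closed.

Say that an admissible coefficient $\varphi$ \emph{preserves} $\kK$ if, in the limiting setting, every solution with coefficient $\varphi$ and datum in $\kK\setminus\{0\}$ almost surely stays in $\kK$ throughout its lifetime.

\begin{lem}\label{le:closure}
Let $\varphi$ be admissible. Suppose that for every $\psi\in\kK\setminus\{0\}$ and $\eps>0$ there are $s>0$, continuous adapted processes $u_n$ in the ball, and stopping times $\tau_n\le s$, with the following properties. All norms are taken on $[0,\tau_n]$.
\begin{enumerate}
\item We have $u_n(0)\rightharpoonup\psi$ and $\PP(\tau_n=s)\ge1-\eps$. For each $t$, the distance from $u_n(t\wedge\tau_n)$ to $\kK$ tends to $0$ in probability.
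\item For some $C$ we have $\|u_n\|_{L^6}\le C$, $\osc_{u_n}(l)^2\le Cl$, and $\limsup\int_E(|\varphi|^2+\sd^{-2})w_n^2\le C$ for all compact $E\subset\oO$.
\item Against each $\chi\in C_c^\infty(\oO)$, $u_n$ satisfies the It\^o equation with coefficient $\varphi$, up to an error which tends to $0$ in probability, uniformly on $[0,\tau_n]$. The driving processes $B^n_k$ are orthogonal continuous martingales with ${\rm d}[B^n_k,B^n_k]\le C{\rm d}t$, and $[B_k^n,B_k^n]_t\to t$ in probability.
\end{enumerate}
Then $\varphi$ preserves $\kK$.
\end{lem}

\begin{proof}
By 2, the drift terms in the equation for $\scal{u_n,\chi}$ are bounded in $L^1_\omega C^{1/6}_t$. The stochastic integrands are bounded. Hence the processes $(u_n(t\wedge\tau_n),t\wedge\tau_n,B^n(t))$ are tight. By Skorokhod's theorem, we may assume that they converge almost surely, uniformly in $t$, to $(u,t\wedge\tau,B)$. By L\'evy's theorem, the $B_k$ are independent Brownian motions for the filtration of the limit.

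The averages of $u_n$ over any fixed interval converge. Together with the oscillation bound, this gives $\1_{[0,\tau_n]}u_n\to\1_{[0,\tau]}u$ in $L^2(\Omega\times[0,s]\times E)$, with the weight $|\varphi|^2+\sd^{-2}$. By the $L^6$ bound, the nonlinearities converge in $L^1$ on the same sets. Each stochastic integral converges by the Kurtz--Protter theorem. The modes $k>k_0$ contribute a variance $O(\sum_{k>k_0}\|\varphi_k\chi\|^2)$, uniformly in $n$.

By 2 and Remark~\ref{rm:weak}, $u$ is therefore the solution with datum $\psi$ on $[0,\tau]$. By 1, it stays in $\kK$ on $[0,s]$ with probability at least $1-\eps$. As $\eps$ is arbitrary, its exit time from $\kK$ is almost surely positive. At a finite exit time, the solution would lie in $\kK\setminus\{0\}$, by closedness and mass conservation. The strong Markov property then rules out any exit.
\end{proof}

We also need a short time estimate. For $\chi\in C_c^\infty(\oO)$, Proposition~\ref{pr:full} applied to $\uU\chi-\chi$ gives
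\begin{equation}\label{eq:short}
\ell_s(\psi)\lesssim\|\psi-\chi\|+s^{1/6}\|\chi\|_{L^6_x}+s\|\chi''\|+s^{1/2}\|\varphi\chi\|.
\end{equation}
Thus $\ell_s(\psi)\to0$ as $s\to0$, uniformly over admissible $\varphi$. Likewise $\ell^n_s(\psi)\to0$ uniformly in $n$.

\subsection{The limiting noise}

\begin{lem}\label{le:limit}
Some admissible coefficient $\varphi$ preserves $\kK$.
\end{lem}

\begin{proof}
In (L), take $\varphi=\phi$. In (D), enumerate the compact dyadic intervals of $\oO$ as $I_1,I_2,\dots$. An orthogonal transformation of $\ell^2$ does not change the law of the noise. So we may assume that $\int_{I_m}\phi^n$ lies in the span of the first $m$ coordinate vectors, for all $m\le n$. Along a subsequence, $\phi^n$ then converges weakly in $L^2_{\rm loc}(\oO;\ell^2)$ to an admissible $\varphi$, and
\begin{equation}\label{eq:strong}
\int_{I_m}(\phi^n-\varphi)\to0\quad\text{strongly in }\ell^2\text{, for every }m.
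\end{equation}
We understand this subsequence to have been chosen before defining $\kK$.

Let $\psi\in\kK\setminus\{0\}$, and let $f_n\rightharpoonup\psi$ be bad. Then $\limsup\|f_n-\psi\|<M_c$. By \eqref{eq:short} and Corollary~\ref{co:remove}, there are $s$ and $K$ such that $\PP(\|u_n\|_{L^6(0,s)}<K)\ge1-\eps$ for large $n$. Let $\tau_n$ be the minimum of $s$ and the time at which this norm reaches $K$. Property 1 of Lemma~\ref{le:closure} follows from \eqref{eq:stillbad}. Properties 2 and 3 follow from \eqref{eq:apriori}, once we know that
\begin{equation}\label{eq:defect}
\int_E|\phi^n-\varphi|^2w_n^2\to0\qquad\text{for every compact dyadic interval }E\subset\oO.
\end{equation}

Only (D) needs a proof. We claim that $g_n=\1_{[0,\tau_n]}\1_E(\phi^n-\varphi)u_n$ is incoherent. Replace $u_n$ by its averages on a dyadic mesh of size $l$. This changes $g_n$ by $O(\sqrt l)$ in $L^2_{\omega,t,x}$, and the averages are $O(l^{-1/2})$. In the definition of the coherence, replace next $\pP^*\psi$ by its averages on a finer mesh of size $l'$. By Lemma~\ref{le:P}, this costs $O(\sqrt{l'/l})$. What remains tends to $0$ by \eqref{eq:strong}, uniformly in $t$ and the test function. Letting $n\to\infty$, then $l'\to0$, and then $l\to0$ proves the claim.

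Lemma~\ref{le:orth} now gives $\int_E\phi^n\cdot(\phi^n-\varphi)w_n^2\to0$. The functions $w_n$ are bounded and equicontinuous on $E$, so weak convergence gives $\int_E\varphi\cdot(\phi^n-\varphi)w_n^2\to0$. Subtracting, we obtain \eqref{eq:defect}.
\end{proof}

\subsection{Weakening one mode}

\begin{lem}\label{le:weaken}
There is $\beta\in(0,1)$, depending only on $\Lambda$, with the following property. If an admissible $\varphi$ preserves $\kK$, then it still does after any one of its components is multiplied by $\beta$.
\end{lem}

\begin{proof}
We treat the component $\varphi_1$. Let $\eta>0$ be small, depending only on $\Lambda$. Fix $\psi\in\kK\setminus\{0\}$ and $s\le1$, and put $\delta=s/n$, $t_j=j\delta$ and $I_j=[t_j,t_{j+1})$.

\medskip\noindent\emph{Step 1: the control.}
On $I_j$, let $a(t)=1$ until $|B_1(t)-B_1(t_j)|$ first reaches $\sqrt\delta$, and let $a(t)=0$ afterwards. By scaling and the law of large numbers, $\int_0^ta\to\alpha t$ uniformly in probability, for a universal $\alpha\in(0,1)$. Set
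\[
N(t)=-\eta\int_0^ta\dd B_1,\qquad h=\frac{N(t_j)-N(t_{j-1})}\delta\ \text{ on }I_j,\qquad R(t)=N(t)-\int_0^th,
\]
with $h=0$ on $I_0$. Then $|h|\le\eta/\sqrt\delta$ and $|R|\le2\eta\sqrt\delta$.

Let $u=u_n$ start from $\psi$ and solve the equation with ${\rm d}B_1+h\dd t$ in place of ${\rm d}B_1$. We switch off the nonlinearity after $\tau_n$, the minimum of $s$ and the time at which the $L^6$ norm reaches $\eta$. By Girsanov's theorem, $u$ conserves the mass and stays in $\kK$ up to $\tau_n$.

A forcing $\varphi_1z$ can be written as $f_2\Gamma$ with $\|f_2\|_\yY\le\|z\|_{L^2_{t,x}}$. Applying this to the new term $-ih\varphi_1u$, we see from Proposition~\ref{pr:full} that $Z^2=\EE\|u\|^2_{(L^6\cap\yY)(0,s)}$ is finite.

\medskip\noindent\emph{Step 2: bounds uniform in $n$.}
On $I_j$ with $j\ge1$, put $\tilde u(t)=\tT(t-t_{j-1})u(t_{j-1})$. Note that $\|h\varphi_1u\|_{L^1_tL^2_x(I_j)}\le\eta\|u\|_{\yY(I_j)}$. Apply Lemma~\ref{le:T} on $I_{j-1}\cup I_j$ and sum over $j$. This gives
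\begin{equation}\label{eq:rem}
\EE\sum_j\|u-\tilde u\|^2_{(\xX_1\cap\yY)(I_j)}\lesssim Z^2,\qquad\text{and so}\qquad\EE\|h(u-\tilde u)\|^2_{L^2(0,s)}\lesssim\eta^2Z^2.
\end{equation}
Next, write
\[
z(t):=-i\int_0^t\tT(t-t')(h\varphi_1\tilde u)\dd t'=\sum_j\big(N(t_j)-N(t_{j-1})\big)z_j(t).
\]
Here $z_j$ is $\fF_{t_{j-1}}$-measurable. It is the Duhamel integral of a function whose $L^1_tL^2_x$ norm is at most $\delta^{-1/2}\|\tilde u\|_{\yY(I_j)}$. The summands are martingale differences, so
\[
\EE\|z\|^2_{L^6\cap\yY}+\sup_ll^{-1}\osc_z(l)^2\lesssim\eta^2\,\EE\sum_j\|\tilde u\|_{\yY(I_j)}^2\lesssim\eta^2Z^2.
\]
The process $u-z-\uU\psi$ solves \eqref{eq:lin} with $v_0=0$ and
\[
f_1=-i\1_{[0,\tau_n]}\nN(u),\qquad f_2\Gamma=bz\Gamma-ih\varphi_1(u-\tilde u),\qquad g=-i\varphi z.
\]
Hence $Z\le Z_0+C(\Lambda)\eta Z$, where $Z_0^2=\EE\|\uU\psi\|^2_{(L^6\cap\yY)(0,s)}$. We fix $\eta$ so that $C(\Lambda)\eta\le\frac12$. Then $\PP(\tau_n<s)\le4Z_0^2/\eta^2$, which is small when $s$ is small. Properties 1 and 2 of Lemma~\ref{le:closure} follow.

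\medskip\noindent\emph{Step 3: the limit equation.}
Let $c=\alpha(\eta-\eta^2/2)$. We claim that for every $\vartheta\in L^2$, uniformly in $t$ and in probability,
\begin{equation}\label{eq:WZ}
\int_0^th\scal{u,\vartheta}\dd t'=\int_0^t\scal{u,\vartheta}\dd N+ic\int_0^t\scal{\varphi_1u,\vartheta}\dd t'+o(1).
\end{equation}
On the left, split $u=\tilde u+(u-\tilde u)$. At the times $t_j$, the first part is a sum of martingale differences, and it varies by $O(\sqrt\delta\|\vartheta\|)$ on each $I_j$. The second part is $O(\|\vartheta\|)$ in $L^2_\omega C^{1/2}_t$, by \eqref{eq:rem}.

This has two consequences. First, all three integrals in \eqref{eq:WZ} are $O(\|\vartheta\|)$ in $L^2_\omega L^\infty_t$, so we may assume that $\vartheta\in C_c^\infty(\oO)$. Second, the left hand side is tight in $C[0,s]$. By the equation, so is $\scal{u,\chi}$ for $\chi\in C_c^\infty(\oO)$, and by density for all $\chi\in L^2$.

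Let $y=\scal{u,\vartheta}$ and $y_k=\scal{u,\varphi_k\vartheta}$. We have ${\rm d}y=-iy_1h\dd t-i\sum y_k\dd B_k$, plus a drift bounded in $L^1_{\omega,t}$. Since $R\to0$ uniformly, It\^o's formula for $yR$ gives
\[
\int_0^tyh=\int_0^ty\dd N+i\int_0^ty_1(\eta a-Rh)+o(1).
\]
The process $\eta a-Rh$ is bounded. Its primitive tends to $ct$, because
\[
\int_0^tRh=\int_0^tR\dd N-\frac12R(t)^2+\frac{\eta^2}2\int_0^ta\longrightarrow\frac{\alpha\eta^2}2t.
\]
As $y_1$ is tight in $C[0,s]$, \eqref{eq:WZ} follows.

Now take $\vartheta=\varphi_1\chi$, and let $\beta^2=1-2c$. Up to $o(1)$, the terms containing $\varphi_1$ in the equation for $\scal{u,\chi}$ become
\[
-i\int\scal{\varphi_1u,\chi}\dd(B_1+N)-\frac{\beta^2}2\int\scal{\varphi_1^2u,\chi}\dd t.
\]
The bracket of $B_1+N$ is $\int(1-\eta a)^2$, which tends to $\beta^2t$. So property 3 holds for the coefficient $(\beta\varphi_1,\varphi_2,\dots)$, with $B_1^n=(B_1+N)/\beta$. Lemma~\ref{le:closure} completes the proof.
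\end{proof}

\subsection{Conclusion of the proof}

Start from the coefficient of Lemma~\ref{le:limit}, and multiply each of its first $n$ components by $\beta^n$. By Lemma~\ref{le:weaken}, the resulting coefficients $\varphi^{(n)}$ preserve $\kK$. They are admissible and tend to $0$ in $L^2_{\rm loc}(\oO;\ell^2)$.

Stop the corresponding solutions with datum $\psi$ at time $s$, or earlier if their $L^6$ norm reaches a small $\eta$. By Proposition~\ref{pr:full} and \eqref{eq:short}, early stopping has probability $O(\ell_s(\psi)^2/\eta^2)$, which is small uniformly in $n$. In the tested equation, the terms containing $\varphi^{(n)}$ are $O(\|\varphi^{(n)}\chi\|)$ in $L^2_\omega L^\infty_t$. So Lemma~\ref{le:closure} shows that the coefficient $0$ preserves $\kK$.

Let $v$ be the deterministic solution with some datum $\psi\in\kK\setminus\{0\}$. It is global and scatters by Theorem~\ref{th:dodson}, which we apply to $O_\pm\psi$ in (D). We claim that
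\begin{equation}\label{eq:late}
\lim_{T\to\infty}\sup_n\ell^n_\infty(v(T))=0.
\end{equation}
Let $\chi$ be smooth, with $\chi=0$ on $x\le1$ and $\chi=1$ on $x\ge2$. Up to an arbitrarily small error in $L^2$, the solution $v(t)$ agrees for all large $t$ with a function
\[
z(t)=\chi(x)\sS(t)\psi_1+\chi(-x)\sS(t)\psi_2,\qquad\hat\psi_1,\hat\psi_2\in C_c^\infty(\RR\setminus\{0\}).
\]
These free waves are $O(t^{-1/2})$ everywhere. On $|x|\le ct$ they are $O(t^{-3})$, together with their derivatives. Therefore $\|(\partial_t-i\Delta)z\|\lesssim t^{-3}$ and $\|\phi^nz\|^2\lesssim t^{-2}$, uniformly in $n$. Proposition~\ref{pr:full} gives $\ell_\infty^n(z(T))\le\|z\|_{L^6(T,\infty)}+CT^{-1/2}$, which proves \eqref{eq:late}.

For every $T$, we have $v(T)\in\kK$. So there is a bad sequence $f_n\rightharpoonup v(T)$, and
\[
\limsup\|f_n-v(T)\|^2\le M_c^2-\|\psi\|^2.
\]
The right hand side does not depend on $T$. For large $T$, \eqref{eq:late} and Corollary~\ref{co:remove} with $r=v(T)$ show that $(f_n)$ is not bad. This contradiction proves Proposition~\ref{pr:rigid}.\qed

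\section{Proofs of the main theorems}\label{sec:end}

\subsection{Proof of Theorem~\ref{th:main}}

Propositions~\ref{pr:conc} and~\ref{pr:rigid} give $M_c=\infty$. So \eqref{eq:renewal} holds for every $M$, and all solutions are global. Uniqueness follows from Remark~\ref{rm:weak} and Lemma~\ref{le:stab}. By conditioning on $\fF_0$, we may assume that the data are deterministic.

By \eqref{eq:renewal} and Lemma~\ref{le:stab} with $v=0$ and $r=0$, there is $K'$ such that $\PP(\|u\|_{\xX_2(0,\infty)}<K'\|u_0\|)\ge\frac12$ for $0<\|u_0\|\le M$. The renewal argument, now applied to $\|u\|_{\xX_2}^5$, gives
\[
\PP\big(\|u\|^5_{\xX_2(0,\infty)}\ge nK'^5\|u_0\|^5\big)\le2^{-n}.
\]
This proves the first assertion.

By \eqref{eq:apriori}, $\tn u$ is finite on $[0,\infty)$. We have
\[
\tT(-t)u(t)=u_0+\int_0^t\tT(-s)\big(bu\Gamma-i\nN(u)\big)\dd s-i\int_0^t\tT(-s)(\phi u)\cdot{\rm d}B.
\]
The first integral converges pathwise as $t\to\infty$, by Lemma~\ref{le:T}. The second is a martingale bounded in $L^2$. So $\tT(-t)u(t)$ has an almost sure limit $\psi$. Let $P_\pm$ be the projections onto $\pm\xi>0$. Then $\1_\pm\sS(t)-\sS(t)P_\pm\to0$ strongly as $t\to\infty$. By \eqref{eq:E}, the second assertion holds with $u_+=P_+E_+\psi+P_-E_-\psi$.

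Finally, stop two solutions when either $L^6$ norm reaches $K$. Lemma~\ref{le:stab}, \eqref{eq:renewal} and \eqref{eq:bound} give
\[
\EE\|u-v\|^2_{\xX(0,\infty)}\le e^{C(1+K^6)}\|u_0-v_0\|^2+Ce^{-cK^6}.
\]
Optimising in $K$ gives the third assertion for $\rho\le2$. Larger $\rho$ follow by interpolation with \eqref{eq:bound}, and random data by Jensen's inequality.\qed

\subsection{Optimality -- proof of Theorem~\ref{th:sharp}}

The idea is to build a sequence of thin reflecting walls. After a reflection, we may assume that $R\int_R^{2R}F$ is unbounded as $R\to\infty$. Choose a rapidly increasing sequence $R_n$, and bounded functions between $0$ and $F$ on $[R_n,2R_n]$ with integral $n/R_n$.

Bisect the $n$-th interval repeatedly, each time keeping the heavier half. Stop as soon as its length $l_n$ and mass $\mu_n$ satisfy $\mu_nl_n\le\frac12$. Then $\mu_nl_n\ge\frac18$ and $\mu_n/l_n\ge n/R_n^2$, so $\mu_nR_n\ge\sqrt{n/8}$. Call the final interval $[b_n,b_n+l_n]$, and call the restricted function $F_n$. Let $V=\sum\sqrt{F_n}$, which belongs to $L^2$.

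We now construct an approximate bound state. Fix a large $n$, and write $b=b_n$ and $k=\pi/b$.

Let $y_1\ne0$ solve $y''+\frac i2\sum_{m<n}F_my=0$ and be constant on $x\le0$. Its slope to the right of these walls is non-zero, because there $\im(\bar y_1y_1')=-\frac12\int\sum_{m<n}F_m|y_1|^2$. Normalise this slope to be $1$. Then $c_1=y_1-\max(x,0)$ is constant on either side of $[0,2R_{n-1}]$, and is bounded independently of $R_n$.

Let $y_2$ solve $y''+\frac i2F_ny=0$, with $y_2=1$ to the right of the $n$-th wall. On the wall, $|y_2-1|\le e^{1/4}-1<\frac12$. Hence its slope to the left of the wall has modulus at least $\mu_n/4$. Renormalise $y_2$ so that this slope is $-1$. Then $c_2=y_2-\max(b-x,0)$ is constant on either side of the wall, and $|c_2|\le6/\mu_n=o(b)$. Also $l_n=o(b)$.

Take $\chi\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ near $0$, and put
\[
\psi_n(x)=\sin(kx)\1_{[0,b]}(x)+kc_1(x)\chi(x/b)+kc_2(x)\chi(x/b-1).
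\]
The Dirac masses of $\psi_n''$ at $0$ and $b$ cancel, so $\psi_n\in H^2$. The error $\mathcal E_n=\psi_n''+\frac i2V^2\psi_n+k^2\psi_n$ consists of terms of size $O(b^{-3}(|c_1|+|c_2|))$, and of $\frac i2\sum_{m<n}F_m\,(\sin kx-kx)$. If $R_n$ grows fast enough, then $\mathcal E_n=o(b^{-2})$ uniformly. After normalising so that $\|\psi_n\|=1$, we get
\[
\|\mathcal E_n\|=o(b^{-2}),\qquad\|V\psi_n\|^2=2\im\scal{\mathcal E_n,\psi_n}=o(b^{-2}),\qquad\|\psi_n\|_{L^{10/9}}\lesssim b^{2/5}.
\]
Take $f_n=\bar\psi_n/n$, and let $Y(t)=ne^{ik^2t}\int u_n(t)\psi_n$. Then $Y(0)=1$, and
\[
{\rm d}Y=ine^{ik^2t}\Big(\int\big(u_n\mathcal E_n-\nN(u_n)\psi_n\big)\dd x\dd t-\int Vu_n\psi_n\dd x\dd B\Big).
\]
Fix $K$ and $T$. On $[0,Tb^2]$, the term with $\mathcal E_n$ and the martingale are $o(1)$ in probability. On the event $\{\|u_n\|_{\xX_2(0,\infty)}\le K/n\}$, the nonlinear term contributes at most $K^5n^{-4}$. So on this event, outside a set of probability $o(1)$, we have $|Y|\ge\frac12$ on $[0,Tb^2]$.

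By H\"older's inequality, this implies $\|u_n(t)\|_{L^{10}_x}\ge cb^{-2/5}/n$ on $[0,Tb^2]$, and hence $\|u_n\|_{\xX_2}\ge cT^{1/5}/n$. Choosing $T$ with $cT^{1/5}>K$, we conclude that $\PP(\|u_n\|_{\xX_2(0,\infty)}\le K\|f_n\|)\to0$.\qed

\begin{thebibliography}{99}
\bibitem{BD} A.~de Bouard and A.~Debussche, A stochastic nonlinear Schr\"odinger equation with multiplicative noise, \emph{Comm. Math. Phys.} 205 (1999).
\bibitem{Bou} J.~Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, \emph{J. Amer. Math. Soc.} 12 (1999).
\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\RR^3$, \emph{Ann. of Math.} 167 (2008).
\bibitem{Dod} B.~Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=1$, \emph{Amer. J. Math.} 138 (2016).
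\bibitem{FX} C.~Fan and W.~Xu, Global well-posedness for the mass-critical stochastic nonlinear Schr\"odinger equation on $\RR$: small initial data, arXiv:1803.03257.
\bibitem{FX2} C.~Fan and W.~Xu, Global well-posedness for the defocusing mass-critical stochastic nonlinear Schr\"odinger equation on $\RR$ at $L^2$ regularity, \emph{Anal. PDE} 14 (2021).
\bibitem{FXZ} C.~Fan, W.~Xu and Z.~Zhao, Long time behavior of stochastic NLS with a small multiplicative noise, arXiv:2111.07212.
\bibitem{FZ} C.~Fan and Z.~Zhao, On long time behavior for stochastic nonlinear Schr\"odinger equations with a multiplicative noise, \emph{Int. Math. Res. Not.} (2024).
\bibitem{FLLS} R.~Frank, M.~Lewin, E.~Lieb and R.~Seiringer, Strichartz inequality for orthonormal functions, \emph{J. Eur. Math. Soc.} 16 (2014).
\bibitem{FKV} R.~Fukuizumi, R.~Killip and M.~Vi\c san, Well-posedness and small-data scattering for mass-critical NLS with stochastic nonlinearity, arXiv:2612.26476.
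\bibitem{HHK} M.~Hadac, S.~Herr and H.~Koch, Well-posedness and scattering for the KP-II equation in a critical space, \emph{Ann. Inst. H. Poincar\'e C} 26 (2009).
\bibitem{HRZ} S.~Herr, M.~R\"ockner and D.~Zhang, Scattering for stochastic nonlinear Schr\"odinger equations, \emph{Comm. Math. Phys.} 368 (2019).
\bibitem{Hor} F.~Hornung, The nonlinear stochastic Schr\"odinger equation via stochastic Strichartz estimates, \emph{J. Evol. Equ.} 18 (2018).
\bibitem{Kat} T.~Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).
\bibitem{KP} T.~Kurtz and P.~Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, \emph{Ann. Probab.} 19 (1991).
\bibitem{NVW} J.~van Neerven, M.~Veraar and L.~Weis, Stochastic integration in UMD Banach spaces, \emph{Ann. Probab.} 35 (2007).
\bibitem{RS} I.~Rodnianski and W.~Schlag, Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials, \emph{Invent. Math.} 155 (2004).
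\bibitem{SV} D.~Stroock and S.~Varadhan, On the support of diffusion processes with applications to the strong maximum principle, \emph{Proc. Sixth Berkeley Symp.}, vol.~III (1972).
\bibitem{Tao} T.~Tao, \emph{Nonlinear dispersive equations}, CBMS 106, Amer. Math. Soc., 2006.
\bibitem{Zha} D.~Zhang, Stochastic nonlinear Schr\"odinger equations in the defocusing mass and energy critical cases, \emph{Ann. Appl. Probab.} 33 (2023).
\end{thebibliography}

\end{document}
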